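\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Per}{\mathcal P}
\newcommand{\Err}{\mathcal E}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
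\newcommand{\Dan}{\Delta^{\rm an}}

\title{The digits of quotients of periods\\
and linear independence over numbers of low complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $p(n,\xi,b)$ be the number of blocks of $n$ digits that occur in the base-$b$ expansion of
a real number $\xi$. We prove that
\[
 p(n,\xi,b)/n\ \longrightarrow\ \infty
\]
in every base whenever $\xi$ is an irrational quotient of two periods of $1$-motives. This
applies to $\log3/\log2$, $\log_{10}2$, $1/\log2$, $\arctan(2)/\pi$ and the
arithmetic-geometric mean of $1$ and $2$; none of these numbers has an automatic or a Sturmian
expansion. More generally, periods that are linearly independent over $\Q$ remain so over the
field generated by all real numbers of linear complexity, in all bases together. Hence $2^\xi$,
$\sin\pi\xi$ and $j(i\xi)$ are transcendental for every irrational $\xi>0$ of linear
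complexity. The proof approximates such numbers by sums of $S$-units with a bounded number of
distinct coefficients, and uses the terms as slopes in an interpolation determinant on a power
of a semiabelian variety. The monomials of this determinant have almost the same degree in each
factor, so the $S$-units cancel in the product formula.
\end{abstract}

\section{Introduction}

\subsection{Quotients of periods}

For $\xi\in\R$ and an integer $b\ge2$ let $p(n,\xi,b)$ be the number of distinct blocks of $n$
consecutive digits in the base-$b$ expansion of the fractional part of $\xi$. We say that $\xi$
has \emph{linear complexity} if $p(n,\xi,b)=O(n)$ for some $b$, and \emph{low complexity} if
$\liminf p(n,\xi,b)/n<\infty$ for some $b$. Automatic and Sturmian expansions have linear
complexity, and so do codings of interval exchanges.

A \emph{period} in this paper is a number $\omega(u)$, where $\omega$ is an invariant $1$-form
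on a connected commutative algebraic group $G$, both defined over $\Qb$, and $u\in\Lie G(\C)$
has $\exp u\in G(\Qb)$. These are the periods of $1$-motives \cite{HW}. They form a
$\Qb$-vector space $\Per$ which contains $1$, $\pi$, the logarithms of algebraic numbers, and
the abelian integrals over $\Qb$ of all three kinds, complete or between algebraic points.

\begin{theorem}\label{thm:digits}
Let $\xi$ be an irrational real number which is a quotient of two periods. Then for every
$b\ge2$
\begin{equation}\label{eq:main}
 \lim_{n\to\infty}\frac{p(n,\xi,b)}n=\infty .
\end{equation}
\end{theorem}

\begin{example}\label{ex:main}
The limit \eqref{eq:main} holds for $\log\alpha/\log\beta$ whenever $\alpha,\beta$ are
multiplicatively independent positive algebraic numbers, and for every irrational real quotient
of two linear forms in logarithms, with algebraic coefficients and constant terms. Instances are
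\[
 \frac{\log3}{\log2},\qquad\log_{10}2,\qquad\frac1{\log2},\qquad\frac{\arctan2}{\pi}.
\]
It also holds for $\tau/i$, where $\tau$ is the period ratio of a rectangular lattice with
algebraic invariants and without complex multiplication, and for the arithmetic-geometric mean
of two distinct positive algebraic numbers. The latter is $\pi$ divided by a complete elliptic
integral of the first kind, and is irrational by a theorem of Schneider.
\end{example}

\subsection{Linear independence}

Theorem~\ref{thm:digits} is the case of two periods in the following statement.

\begin{theorem}\label{thm:main}
Let $F\subset\R$ be the field generated by all numbers of linear complexity together with one
number of low complexity. Periods that are linearly independent over $\Q$ are linearly
independent over $F$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\xi$ be irrational and of low complexity, and let $\zeta=f(\xi)$ with $f\in\Qb(X)$ not
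constant.
\begin{enumerate}
\item No non-zero polynomial with coefficients in $\Per$ vanishes at $\xi$. In particular
$\zeta$ is defined, and it is not a quotient of two periods.
\item The numbers $e^\zeta$, $\sin\pi\zeta$ and $\alpha^\zeta=e^{\zeta\log\alpha}$, with
$\alpha\in\Qb^\times$ and $\log\alpha\ne0$, are transcendental.
\item If $\operatorname{Im}\zeta>0$, the modular invariant $j(\zeta)$ is transcendental.
\item If $\log\alpha_1,\dots,\log\alpha_k$ are logarithms of algebraic numbers, linearly
independent over $\Q$, then $1,\log\alpha_1,\dots,\log\alpha_k$ are linearly independent over
$\Qb(\xi)$.
\end{enumerate}
\end{corollary}

Thus the theorems of Hermite--Lindemann, Gelfond--Schneider, Schneider and Baker keep their
conclusions when a number of low complexity is adjoined to the field of exponents or
coefficients. The proofs of the three statements above are in Section~\ref{sec:proofs}.

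\subsection{Context and method}

\paragraph{Relation to earlier work.}
The numbers of Example~\ref{ex:main} are expected to be normal, so that $p(n,\xi,b)=b^n$. Every
irrational number has $p(n,\xi,b)\ge n+1$ \cite{MH}. Adamczewski and Bugeaud \cite{AB} proved
\eqref{eq:main} for algebraic irrationals with the Subspace Theorem. The corresponding problem
for classical transcendental constants is discussed in \cite{A}. The bounds obtained there and
by Bugeaud and Kim \cite{BK1,BK2} are linear in $n$ and need an irrationality exponent close to
$2$ (below $2.324\ldots$ in \cite{BK2}). Yu \cite{Y} recently proved
$\limsup p(n,\pi,b)/n\ge2$ from a Ridout inequality for $\pi$. These approaches do not reach
$\log3/\log2$, whose irrationality exponent is only known to be at most $3$ \cite{L}; as far as
we know, it had not been excluded that its binary expansion is Sturmian. We do not improve that
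exponent, and the proof needs no sharp exponent. The linear relations between periods with
algebraic coefficients are described by the theorems of Baker \cite{Ba} and W\"ustholz
\cite{W,HW}.

The determinant belongs to the method of interpolation with separated weights introduced in
\cite{OAI}, which builds on Laurent's interpolation determinants \cite{La}. From \cite{OAI} we
take the weighted simplices, the truncation of the local primitive, and the passage from an
inequality on curves to interpolation. Slopes of large height, centers separated by characters,
and the elimination of coordinates along a curve are used for tori in \cite{L,C};
Section~\ref{sec:interp} proves the version we need for semiabelian varieties. Counting a box
of centers modulo one lattice direction is as in \cite{CC}. Divisibility of the determinant by
high powers of a slope is used for $\pi$ in \cite{B,Y}. Treating many $S$-unit terms of a series
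as separate coordinates is an idea of Corvaja and Zannier \cite{CZ}, the choice of a space of
monomials of slow growth is Steinmetz's \cite{St}, and Lemma~\ref{lem:words} is a variant of the
usual analysis of Rauzy graphs with few branchings \cite{Fe}.

\paragraph{The idea.}
Suppose that $\xi$ has $O(n)$ blocks of length $n$. Then almost every block has a forced
continuation, and to precision $e^{-kn}$ the number $\xi$ is a sum of $O(k)$ powers of $b$
multiplied by rationals of logarithmic height $O(n)$. The number of distinct multipliers is
bounded independently of $k$. Multiplying a linear relation between periods by products of
these powers of $b$, we obtain a vector $\ell\in\Q^D$ and approximate relations that fill a
fixed proportion of the lattice of periods of $G^D$. The coordinates of $\ell$ are $S$-units
up to factors whose height is $O(1/k)$ times the precision.

We use such vectors as slopes in a determinant $\Delta$. If the slopes of one factor of $G^D$
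vanish, the matrix loses most of its rank. This forces every monomial of $\Delta$ to spend
almost exactly $1/D$ of its degree on each factor, and the $S$-units then contribute nothing to
the product formula. The matrix also loses most of its rank, up to a very small error, when one
period vanishes. So the approximate relations give a saving which does not depend on $k$, while
the cost is $O(1/k)$.

\paragraph{Organization and conventions.}
Section~\ref{sec:inputs} collects facts on algebraic groups. Section~\ref{sec:sparse} reduces
everything to an inequality, Theorem~\ref{thm:ineq}, and
Sections~\ref{sec:construction}--\ref{sec:end} prove it. We write $h$ for the absolute
logarithmic height. For a finite set $S$ of primes, an $S$-unit is a rational number
$\pm\prod_{p\in S}p^{e_p}$. The coefficient of a monomial $t^\tau$ in a series $f$ is
$[t^\tau]f$.

\section{Inputs on algebraic groups}\label{sec:inputs}

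\begin{lemma}\label{lem:group}
For finitely many periods $\mu_i$ there are a number field $K\subset\C$, an extension
\[
 0\longrightarrow\Ga\longrightarrow G\overset{\pi}{\longrightarrow}A\longrightarrow0
\]
over $K$ of a semiabelian variety $A$ of dimension $g\ge1$, an invariant form $\omega$ on $G$
over $K$ which is $dx$ on $\Ga$, and $\Z$-independent points $P_1,\dots,P_r\in G(K)$, $r\ge0$,
such that:
\begin{enumerate}
\item[(a)] a rational map from a complex curve to $G$ is constant if it pulls $\omega$ back
to $0$;
\item[(b)] all $\mu_i$ lie in $\omega(\Lambda_\Q)$, where
$\Lambda=\{\lambda\in\Lie G(\C):\exp\lambda\in\sum_k\Z P_k\}$ and
$\Lambda_\Q=\Lambda\otimes\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_i=\omega_i(u_i)$ on $G_i$. On $\Ga\times\Gm\times\prod G_i$ take the form
$dx+dy/y+\sum\omega_i$. The largest connected algebraic subgroup over $\C$ on which it vanishes
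is stable under $\operatorname{Aut}(\C/\Qb)$, hence defined over $\Qb$. Let $G$ be the
quotient and $\omega$ the induced form; it vanishes on no subgroup of positive dimension. So
the maximal vector subgroup of $G$ has dimension at most $1$, and it is the image of $\Ga$. The
quotient $A$ is semiabelian, and $A\ne0$ because $\Gm$ has a non-trivial image. A multiple of
the group generated by the images of the $\exp u_i$ is free; a basis $P_k$ of it gives (b).

For (a), the differences of points of the curve $C$ generate a connected algebraic subgroup,
which is the image of some $C^{2k}$ under an alternating sum. If $\omega$ pulls back to $0$ on
$C$, it vanishes on this subgroup, which is therefore trivial.
\end{proof}

The group $\Lambda$ is free of finite rank; we fix a norm on $\Lambda\otimes\R$. Its subgroup
$\Lambda_0=\ker\exp_G$ maps isomorphically onto $\ker\exp_A$, and $2\pi i\in\omega(\Lambda_0)$.
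After enlarging $K$, there is an embedding of $A$ in a projective space over $K$, with closure
$\bar A$, which has the following properties for some constant $c$.
\begin{enumerate}
\item[(A1)] $\exp_A$ is given by a vector $\Theta$ of entire functions with
$\bigl|\log\|\Theta(z)\|\bigr|\le c(1+\|z\|^2)$.
\item[(A2)] $h\bigl(\sum_kj_k\pi P_k\bigr)\le c(1+\max_kj_k^2)$ for $j\in\Z^r$.
\item[(A3)] There are finitely many \emph{addition laws}: vectors $\mathcal A(x,x')$ of
bihomogeneous forms over $\mathcal O_K$, all of one bidegree, whose value at a point of
$A\times A$ is zero or represents $x+x'$. At every point one of them is not zero.
\item[(A4)] Let $s_0$ be a rational section of $\pi$, regular at $0$, with $s_0(0)=0$. There
is a vector $E(t)$ of series in $\mathcal O_K[[t_1,\dots,t_g]]$ which parametrizes $A$ near
$0$, such that the primitive $\varphi(t)$ of $E^*s_0^*\omega$ with $\varphi(0)=0$ has its first
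derivatives in $\mathcal O_K[[t]]$. These series converge near $0$ at every embedding of $K$.
\end{enumerate}
For (A1) and (A2) see \cite{Se,FW}; the coordinates of $\Theta$ are theta functions times
exponentials of linear forms. (A3) says that addition is a morphism. (A4) is Eisenstein's
theorem on algebraic power series, after the local parameters have been rescaled. By Euler's
identity, $k$ is a denominator for the part of $\varphi$ of degree $k$.

\section{Sparse numbers}\label{sec:sparse}

Let $\mathcal N$ be an infinite set of positive integers.

\begin{definition}\label{def:sparse}
A real number $\xi$ is \emph{$\mathcal N$-sparse} if there are an integer $C$ and a finite set
$S$ of primes with the following property. For every integer $k\ge1$ there is $B$ such that
for all large $n\in\mathcal N$
\[
 \Bigl|\xi-\sum_{l=1}^Cc_lY_l\Bigr|\le e^{-kn},
\]
where $c_l\in\Q$, $h(c_l)\le Cn$, and each $Y_l$ is a sum of at most $B$ $S$-units of height at
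most $Bn$.
\end{definition}

The essential point is that $C$ does not depend on $k$. Adding or multiplying two such
approximations, taken with $k+1$ in place of $k$, shows that the $\mathcal N$-sparse numbers
form a ring containing $\Q$.

\begin{lemma}\label{lem:words}
If $p(n,\xi,b)\le C_0n$ for all $n\in\mathcal N$, then $\xi$ is $\mathcal N$-sparse.
\end{lemma}

\begin{proof}
Let $a_1a_2\ldots$ be the digits, and write $p(n)$ for $p(n,\xi,b)$. For large
$n\in\mathcal N$ there is $\nu$ with $\lfloor n/2\rfloor\le\nu<n$ and
$p(\nu+1)-p(\nu)\le2C_0$; also $p(\nu)\le C_0n$.

Let $w=w_1\ldots w_\nu$ be a block that occurs. There is at most one digit $x$ such that $wx$
has a period at most $\nu/2$: if $wx$ and $wx'$ have such periods $e$ and $e'$, then
$x=w_{\nu+1-e}=w_{\nu+1-e-e'}=w_{\nu+1-e'}=x'$. Choose a digit $x(w)$ such that $wx(w)$
occurs, taking the one with a period at most $\nu/2$ if that block occurs. Call the remaining
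blocks of length $\nu+1$ that occur \emph{exceptional}. There are at most $2C_0$ of them. They
have no period at most $\nu/2$, so two occurrences of the same exceptional block are more than
$\nu/2$ apart.

Put $w^+=w_2\ldots w_\nu x(w)$, and let $y(w)\in[0,1]$ be the number whose digits are the
first digits of $w,w^+,w^{++},\dots$. This sequence of blocks takes at most $p(\nu)$ values, so
$y(w)$ is rational with denominator at most $b^{C_0n}$. We have $by(w)=w_1+y(w^+)$. With
$w^{(i)}=a_{i+1}\ldots a_{i+\nu}$ and $d_i=y(w^{(i+1)})-y\bigl((w^{(i)})^+\bigr)$ this reads
$by(w^{(i)})=a_{i+1}-d_i+y(w^{(i+1)})$. Summing,
\[
 \xi=\lfloor\xi\rfloor+y(w^{(0)})+\sum_{i\ge0}d_ib^{-i-1}.
\]
Here $|d_i|\le1$, the number $d_i$ depends only on the block $a_{i+1}\ldots a_{i+\nu+1}$, and
it is $0$ unless that block is exceptional. The terms with $i\ge2kn$ add up to at most
$e^{-kn}$ in absolute value. Among the others each exceptional block appears at most $12k+1$
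times. Grouping them by blocks gives the required approximation.
\end{proof}

The following inequality is proved in Sections~\ref{sec:construction}--\ref{sec:end}. Let
$K,G,\omega,\Lambda$ be as in Lemma~\ref{lem:group} and put
\[
 q=r+3g,\qquad\ell\cdot\gamma=\sum_{a=1}^D\ell_a\gamma_a\in\Lambda_\Q
 \quad(\ell\in\Q^D,\ \gamma\in\Lambda_\Q^D).
\]

\begin{theorem}\label{thm:ineq}
Let $D\ge1$, $\kappa>0$, and let $\mathcal R$ be a subspace of $\Lambda_\Q^D$. For $N$ in an
infinite set of positive integers let $\ell(N)\in\Q^D$ be given, such that
\begin{enumerate}
\item[(i)] $\ell_a(N)=c_a(N)u_a(N)$, where $c_a(N)\in\Z$, $|c_a(N)|\le e^{\kappa N}$, and
$u_a(N)$ is an $S$-unit of height $O(N)$, for a fixed finite $S$;
\item[(ii)] each proper subspace of $\Q^D$ contains $\ell(N)$ for only finitely many $N$;
\item[(iii)] $|\omega(\ell(N)\cdot\gamma)|=O\bigl(e^{-N}\|\ell(N)\cdot\gamma\|\bigr)$ for every
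$\gamma\in\mathcal R$, as $N\to\infty$.
\end{enumerate}
Then $\dim\mathcal R\le4q\,[K:\Q]\,\kappa D$.
\end{theorem}

The heights of the $S$-units do not enter the conclusion.

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:words} there is one infinite set $\mathcal N$ such that all the generators of
$F$ are $\mathcal N$-sparse. Suppose that $\sum_i\xi_i\mu_i=0$, where the periods $\mu_i$ are
linearly independent over $\Q$ and the $\xi_i\in F$ are not all zero. After clearing
denominators the $\xi_i$ are $\mathcal N$-sparse. Write $\mu_i=\omega(\lambda_i)$ with
$\lambda_i\in\Lambda_\Q$. The $\lambda_i$ are linearly independent, so
$\sum\xi_i\lambda_i\ne0$ in $\Lambda\otimes\R$.

Collect the coefficients of Definition~\ref{def:sparse} for all $i$ and put them over a common
denominator. We obtain $C$, independent of $k$, and for every $k$ and large $n\in\mathcal N$
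approximations
\[
 f_i=c_0^{-1}\sum_{l=1}^Cc_lY_{i,l},\qquad|\xi_i-f_i|\le e^{-kn},
\]
with integers $c_0\ne0$ and $c_1,\dots,c_C$ of absolute value at most $e^{Cn}$. Fix
$k>8q[K:\Q]C^2$. On an infinite subset of $\mathcal N$ each $Y_{i,l}$ has a constant number of
terms; let $u_1,\dots,u_{B'}$ be all these terms, regarded as sequences in $n$. By a diagonal
argument we may assume that every rational polynomial in the sequences $c_l,u_j$ is either zero
for all large $n$ or non-zero for all large $n$. We identify sequences that agree for large $n$.

Let $V_j$ be the $\Q$-span of the monomials of degree at most $j$ in $u_1,\dots,u_{B'}$. Since
$1\le\dim V_j\le(j+1)^{B'}$, there is $j$ with $\dim V_{j+1}\le2\dim V_j$. The space
$V=\sum_{l=1}^Cc_lV_{j+1}$ has a basis $\ell_1,\dots,\ell_D$ consisting of products of one
$c_l$ and one monomial, and $D\le2C\dim V_j$. Conditions (i) and (ii) hold with $N=kn$ and
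$\kappa=C/k$.

For $Y\in V_j$ the sequences $c_0f_iY$ lie in $V$. So there is a unique
$\gamma(Y)\in\Lambda_\Q^D$ with
\[
 \ell\cdot\gamma(Y)=c_0Y\sum_if_i\lambda_i,\qquad\text{and then}\qquad
 \omega(\ell\cdot\gamma(Y))=c_0Y\sum_i(f_i-\xi_i)\mu_i .
\]
As $\sum f_i\lambda_i$ tends to a non-zero limit, the linear map $Y\mapsto\gamma(Y)$ is
injective, and its image $\mathcal R$ satisfies (iii). Theorem~\ref{thm:ineq} gives
$\dim V_j\le4q[K:\Q]\cdot(C/k)\cdot2C\dim V_j$, against the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
If $\xi=\mu_1/\mu_2$ is irrational, then $\mu_1,\mu_2$ are linearly independent over $\Q$ and
dependent over $\Q(\xi)$. By Theorem~\ref{thm:main}, $\xi$ is not of low complexity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Algebraic numbers are periods, so $\xi$ is transcendental. If $\sum_i\mu_i\xi^i=0$, expand the
$\mu_i$ in a $\Q$-basis of their span. Theorem~\ref{thm:main} gives rational polynomials that
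vanish at $\xi$; hence all $\mu_i$ are $0$. If $f=f_1/f_2$ and $\zeta=\mu_1/\mu_2$, the
polynomial $\mu_2f_1-\mu_1f_2$ is not zero and vanishes at $\xi$. This proves (1).

If $e^{\zeta\mu}$ is algebraic for a period $\mu\ne0$, then $\zeta\mu$ is a period, against
(1); the cases $\mu=1,\ i\pi,\ \log\alpha$ give (2). If $j(\zeta)$ is algebraic, then $\zeta$
is the period ratio of an elliptic curve over $\Qb$, which gives (3). For (4), clear
denominators in a relation and arrange it by powers of $\xi$. By (1) each coefficient vanishes,
and by Baker's theorem \cite{Ba} each of these relations over $\Qb$ is trivial.
\end{proof}

\section{The construction}\label{sec:construction}

Assume the hypotheses of Theorem~\ref{thm:ineq}, with $\mathcal R\ne0$.

\paragraph{Limits and a basis.}
Along a subsequence the limits
\[
 \varepsilon_{a,p}=\lim N^{-1}\log|u_a(N)|_p\qquad(p\in S\cup\{\infty\})
\]
exist, and $\sum_p\varepsilon_{a,p}=0$ for every $a$. For $\gamma\in\Lambda_\Q^D$ put
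$\varepsilon(\gamma)=\max\{\varepsilon_{a,\infty}:\gamma_a\ne0\}$, with
$\varepsilon(0)=-\infty$. Two flags always have a common adapted basis. So there is a basis
$\mathcal B\subset\Lambda^D$ of $\Lambda_\Q^D$ which contains a basis of $\mathcal R$ and a
basis of each subspace $\{\gamma:\varepsilon(\gamma)\le t\}$.

\paragraph{Parameters.}
Let $\eta\in(0,\frac18)$ be rational and let $v\ge1$ and $m>D$ be integers; they are chosen in
Section~\ref{sec:end}. Put
\begin{equation}\label{eq:params}
 d=gD,\qquad\theta=1-\eta,\qquad\sigma=\eta^2/5,\qquad
 Q=\bigl\lfloor\theta^{-(1-\eta)m/(qD)}\bigr\rfloor .
\end{equation}
We shall select values $w_1<\dots<w_m$ of $N$. From now on $\ell_i=(\ell_{i,a})_a$ denotes the
vector $\ell(w_i)$. For a large integer $H$ divisible by $vQ^3$ put
\[
 T=H/v,\qquad L=T/Q^3,\qquad H'=\lfloor H/w_1\rfloor .
\]
The letter $c$ denotes constants that depend only on the group data, on $D$ and on
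$\mathcal B$. Constants $c_Q$ may also depend on $\eta$, $m$ and the choices in the next
paragraph, but not on the $w_i$, the $\ell_i$ or $H$. We write $\Err$ for any quantity
\begin{equation}\label{eq:err}
 \Err=cT+c_QH'+o(H),
\end{equation}
where $o(H)$ refers to $H\to\infty$ with everything else fixed.

\paragraph{Centers.}
Choose $\lambda^{(k)}\in\Lambda$ with $\exp\lambda^{(k)}=P_k$. For $j$ in the box
$\{0,\dots,Q-1\}^{D\times r}$ put
\[
 \lambda_j=\Bigl(\sum_kj_{a,k}\lambda^{(k)}\Bigr)_a\in\Lambda^D,\qquad
 P_{j,a}=\sum_kj_{a,k}P_k .
\]
Write $z_\lambda$ for the image of $\lambda$ in $\Lie A$ or in $(\Lie A)^D$, and
$z_j=z_{\lambda_j}$. Let $\mathcal Z\subset\Lie A(\C)$ be the finite set of all components of
the points $z_j+kz_\gamma$ with $\gamma\in\mathcal B$ and $0\le k<Q$. Choose a form $F_0$ over
$K$ that vanishes on $\bar A\setminus A$ and nowhere on $\exp\mathcal Z$. The set
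$U=\{F_0\ne0\}\subset A$ is affine, so $\pi$ has a section $s$ over $U$. Put $\varpi=s^*\omega$,
a closed regular $1$-form on $U$. The rational function
\[
 \rho(x,x')=s(x+x')-s(x)-s_0(x')\in\Ga
\]
is regular and zero on $U\times\{0\}$. Write $\rho=\rho_1/\rho_0$ with bihomogeneous forms over
$\mathcal O_K$ such that $\rho_0(\pi P_{j,a},0)\ne0$ for all $j,a$. Comparing differentials
gives
\begin{equation}\label{eq:prim}
 \int_x^{x+E(t)}\varpi=\varphi(t)+\rho(x,E(t))\qquad(x\in U).
\end{equation}
The \emph{center} with index $j$ is the point $(x,X)$ of $U^D\times\mathbb A^m$ with
\[
 x_a=\pi P_{j,a},\qquad X_i=\sum_a\ell_{i,a}\bigl(s(\pi P_{j,a})-P_{j,a}\bigr).
\]

\paragraph{Weights.}
At any point of $U^D\times\mathbb A^m$ we use local coordinates $(t,y)$. Here $t$ is a system
of $d$ local parameters on $A^D$, and $y_i$ vanishes at the point and satisfies
\begin{equation}\label{eq:dy}
 dy_i=dX_i-\sum_a\ell_{i,a}\,\varpi(x_a).
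\end{equation}
The \emph{weight} of $t^\tau y^\beta$ is $v|\tau|+w\cdot\beta/\theta$, where
$w\cdot\beta=\sum w_i\beta_i$. The \emph{index} of a function or section at the point is the
least weight in its expansion. It does not depend on the choice of $t$.

\paragraph{The matrix.}
Let $P=P_{j,a}$. By (A2), $\pi P$ has integral coordinates whose conjugates are at most
$e^{cQ^2}$ in modulus. With these coordinates and an addition law that is not zero at
$(\pi P,0)$ put
\[
 \Xi_{j,a}(t)=\mathcal A(\pi P,E(t)),\qquad
 \psi_{j,a}(t)=s(\pi P)-P+\varphi(t)+\rho(\pi P,E(t)).
\]
A column is a product $F(x)X^\alpha$, where $F$ is a monomial of degree $L$ in the coordinates
of each of $x_1,\dots,x_D$ and $w\cdot\alpha\le H$; thus $|\alpha|\le H'$. A row is a triple
$(j,\tau,\beta)$ with $t^\tau y^\beta$ of weight less than $H$. Writing $t=(t_a)_{a\le D}$, the
entry is
\begin{equation}\label{eq:entry}
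 [t^\tau y^\beta]\ F\bigl((\Xi_{j,a}(t_a))_a\bigr)
 \prod_{i=1}^m\Bigl(y_i+\sum_a\ell_{i,a}\psi_{j,a}(t_a)\Bigr)^{\alpha_i}.
\end{equation}
Let $M$ be the number of rows, and $N(\theta')$ the number of $\delta\in\Z_{\ge0}^m$ with
$w\cdot\delta<\theta'H$. Counting lattice points in simplices gives, as $H\to\infty$,
\begin{equation}\label{eq:counts}
 M\sim\frac{Q^{rD}T^d(\theta H)^m}{(m+d)!\prod w_i},\qquad
 N(\theta')\sim\frac{(\theta'H)^m}{m!\prod w_i},\qquad
 \frac1M\sum_{\rm rows}w\cdot\beta\sim\frac{m\theta H}{m+d+1}.
\end{equation}

We shall often use the following fact. At each center, multiply all the series in
\eqref{eq:entry} by one series with constant term $1$, or add to each coordinate terms of
strictly larger weight. This acts on the rows by a unipotent matrix, so it changes no minor of
size $M$.

\section{Interpolation}\label{sec:interp}

\begin{proposition}\label{prop:interp}
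For all large $m$ there is $W\ge1$, independent of the $w_i$ and the $\ell_i$, with the
following property. Suppose that
\begin{enumerate}
\item[(I1)] $w_i>Ww_1\cdots w_{i-1}$ for $1\le i\le m$;
\item[(I2)] any $D$ of the vectors $\ell_i$ are linearly independent;
\item[(I3)] each $\ell_i$, as a linear form, is injective on $\{0,\dots,Q-1\}^D$.
\end{enumerate}
Then the matrix \eqref{eq:entry} has rank $M$ for arbitrarily large $H$.
\end{proposition}

We work over $\C$. A \emph{curve} is a smooth projective curve $C$ with a non-constant rational
map $(x,X)$ to $U^D\times\mathbb A^m$. Its degree, and its contact at a point $p$ that maps to
a center, are
\begin{gather*}
 \deg C=\frac LH\sum_a\deg x_a^*\mathcal O(1)
 +\sum_{p\in C}\max\Bigl(0,\max_i\frac{-\ord_pX_i}{w_i}\Bigr),\\
 \nu_p=\min\Bigl(\frac{\ord_pt}v,\ \min_i\frac{\theta\ord_py_i}{w_i}\Bigr),
\end{gather*}
where $\ord_pt$ is the least order of the $d$ parameters. A function of index at least $k$ at
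the center has order at least $k\nu_p$ at $p$.

The first lemma is stated with fewer coordinates, as the second one requires. Let
$1\le D'\le D$, let $I\subset\{1,\dots,m\}$ have at least $m-D$ elements, and let the slopes
$\ell_i\in\C^{D'}$, $i\in I$, be arbitrary. Take as centers at most $Q^{rD}$ points of
$U^{D'}\times\mathbb A^I$ whose coordinates $x_a$ are among the $\pi P_{j,a'}$. The definitions
above apply without change.

\begin{lemma}\label{lem:generic}
For large $m$ and $W$, and under {\rm(I1)}, every curve in $U^{D'}\times\mathbb A^I$ on which
no $dy_i$ vanishes identically satisfies $\deg C\ge(1+2\sigma)\sum_p\nu_p$.
\end{lemma}

\begin{proof}
Suppose that $C$ violates the inequality; then it meets a center. Put $d'=gD'$, let $c_1$ be
the degree of the addition laws in $x$, and let $H$ be large.

\emph{An auxiliary polynomial.} We look for $P(x,X)$, not zero on
$A^{D'}\times\mathbb A^I$, of degree $\lfloor L/(2c_1)\rfloor$ in each $x_a$ and with exponents
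$w\cdot\alpha\le H$ in $X$, which has index at least $(1+4\sigma)H$ at every center. As in
\eqref{eq:counts}, the number of conditions divided by the number of unknowns is at most
\[
 c\,Q^{rD+3d}\theta^m(1+4\sigma)^m\le c\bigl(\theta^\eta(1+4\sigma)\bigr)^m
 \le c\,e^{-\eta^2m/5}.
\]
So $P$ exists for large $m$.

\emph{Its derivatives.} Choose a linear combination $\mathcal A$ of the addition laws that is
not zero at any $(\pi P_{j,a},0)$. Let $\Omega$ be the open set where $x_a\in U$,
$\mathcal A(x_a,0)\ne0$ and $\rho_0(x_a,0)\ne0$ for all $a$. Define $P_{\tau,\beta}(x,X)$ as the
coefficient of $t^\tau y^\beta$ in
\[
 \prod_a\rho_0(x_a,E(t_a))^{H'}\cdot P\Bigl(\bigl(\mathcal A(x_a,E(t_a))\bigr)_a,\
 \Bigl(X_i+y_i+\sum_a\ell_{i,a}\bigl(\varphi(t_a)+\rho(x_a,E(t_a))\bigr)\Bigr)_i\Bigr).
\]
These are polynomials with exponents $w\cdot\alpha\le H$ in $X$. They are homogeneous in each
$x_a$ of one degree, which is at most $L/2+c_QH'\le L$ when $W$ is large. By \eqref{eq:prim},
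the substitution is a translation in the local coordinates formed by $y$ and the logarithm of
$A^{D'}$, followed by multiplication by a unit. Hence at every point of $\Omega$:
\begin{itemize}
\item $P$ has index at least $k$ if and only if all $P_{\tau,\beta}$ with $(\tau,\beta)$ of
weight less than $k$ vanish;
\item the index of $P_{\tau,\beta}$ is at least that of $P$ minus the weight of $(\tau,\beta)$.
\end{itemize}
If $P_{\tau,\beta}$ is not zero on $C$, it has at most $H\deg C$ zeros there. For weights up to
$2\sigma H$ it would have at least $(1+2\sigma)H\sum\nu_p$. So $P$ has index at least
$2\sigma H$ along the part of $C$ in $\Omega$.

\emph{A component of high multiplicity.} Put $H_1=2\sigma H/(d+m+1)$. For $1\le l\le d+m+1$ the
points of $\Omega$ where $P$ has index at least $lH_1$ form a proper closed set. Choose nested
irreducible components of these sets that contain the curve. For reasons of dimension, two
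consecutive ones, for $l$ and $l+1$, are the same variety $Z$. Let $k\ge1$ be its codimension,
and $\mathfrak a$ the ideal generated by the $P_{\tau,\beta}$ of weight less than $lH_1$. Then
$Z$ is a component of the zero set of $\mathfrak a$, and the elements of $\mathfrak a$ have index
at least $H_1$ along $Z$. Let $\mathfrak l$ be the length of $\mathcal O/\mathfrak a$ at the
generic point of $Z$.

Consider the cotangent space of $Z$ at a general point. Let $\mathcal V$ be the span of the
differentials $dt$ in it, and $e=\dim\mathcal V$. Choose $J\subset I$ greedily, in increasing
order, such that the $dX_i$, $i\in J$, form a basis modulo $\mathcal V$. Let $J'\subset I$ be any
set such that the $dy_i$, $i\in J'$, and $e'$ of the $dt$ form a basis. We claim that
\begin{equation}\label{eq:bezout}
 \frac1{k!}\Bigl(\frac{H_1}v\Bigr)^{d'-e'}\prod_{i\in I\setminus J'}\frac{\theta H_1}{w_i}
 \ \le\ \mathfrak l\ \le\ c\,k!\,L^{d'-e}\prod_{i\in I\setminus J}\frac H{w_i}.
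\end{equation}
For the lower bound, fix the coordinates of the second basis. This gives a slice transversal to
$Z$. Since $\mathcal O/\mathfrak a$ is Cohen--Macaulay at a general point of $Z$, the colength
of $\mathfrak a$ on the slice is $\mathfrak l$. It is at least the number of monomials of weight
less than $H_1$ in the remaining coordinates, hence at least the volume of their simplex.

The upper bound is B\'ezout's inequality on $\bar A^{D'}\times(\mathbb P^1)^I$, as in
\cite[Proposition~2.3]{Fa}. Let $\mathcal H$ be the class of $\mathcal O(1,\dots,1)$ on
$\bar A^{D'}$ and $\mathcal H_i$ that of a point on the $i$-th line. Intersect $k$ general
combinations of the generators in turn, and before each new intersection discard the components
on which all generators vanish; none of these contains $Z$. All classes involved are nef, so
\[
 \mathfrak l\cdot\Bigl(\bar Z\cdot\mathcal H^e\prod_{i\in J}\mathcal H_i\Bigr)\le
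 \Bigl(L\mathcal H+\sum_{i\in I}\frac H{w_i}\mathcal H_i\Bigr)^k\cdot
 \mathcal H^e\prod_{i\in J}\mathcal H_i .
\]
The intersection number on the left is positive by the choice of $J$. This gives
\eqref{eq:bezout}.

\emph{Conclusion.} We have $dy_i\equiv dX_i$ modulo $\mathcal V$. If $J=I$, take $J'=I$. Then
$k=d'-e\le d$, and \eqref{eq:bezout} becomes $(2\sigma Q^3/(d+m+1))^k\le c$. This is false for
large $m$, because $Q$ grows exponentially.

Otherwise let $i$ be the largest element of $I\setminus J$. Then $dy_i$ lies in the span of
$\mathcal V$ and the $dy_l$ with $l\in J$, $l<i$, and the $dy_l$ with $l>i$ are independent
modulo this span. Moreover $dy_i\ne0$ at a general point of $Z$; if not, $y_i$ would be locally
constant on $Z$, and so on $C$. Hence we can choose $J'$ to contain all $l\in I$ with $l\ge i$.
Both sides of \eqref{eq:bezout} are homogeneous of degree $k$ in $H$, so it gives
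$\prod_{J'}w_l\le W\prod_Jw_l$ with $W$ independent of the weights, the slopes and the curve.
Then $w_i\le Ww_1\cdots w_{i-1}$, against (I1).
\end{proof}

\begin{lemma}\label{lem:curve}
For large $m$ and $W$, and under {\rm(I1)--(I3)}, the centers of
Section~\ref{sec:construction} are distinct, and every curve satisfies
$\deg C\ge(1+\sigma)\sum_p\nu_p$.
\end{lemma}

\begin{proof}
Let $n_i$ be a common denominator of the $\ell_{i,a}$ and consider the morphism
\[
 \Psi_i:U^D\times\mathbb A^m\to G,\qquad\Psi_i(x,X)=\sum_a(n_i\ell_{i,a})s(x_a)-n_iX_i .
\]
It pulls $\omega$ back to $-n_i\,dy_i$. Its value at the center $j$ is
$\sum_k\bigl(n_i\sum_a\ell_{i,a}j_{a,k}\bigr)P_k$, which determines $j$ by (I3).

We may assume that $C$ meets a center. Let $I_0$ be the set of $i$ with $dy_i=0$ on $C$. If it is
empty, Lemma~\ref{lem:generic} applies. Otherwise some $\Psi_i$ is constant on $C$, by
Lemma~\ref{lem:group}(a), and $C$ meets exactly one center.

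Suppose that $|I_0|\ge D$. By (I2) and \eqref{eq:dy}, each $x_a^*\varpi$ is the differential of
a rational function $f_a$. Then $s(x_a)-f_a$ is constant, so $x_a$ is constant, and
$y_i-X_i$ is constant for all $i$. Some $X_i$ is not constant, and
$\sum\nu_p\le\theta\deg(X_i)/w_i\le\theta\deg C$. This suffices, as $(1+\sigma)\theta<1$.

Suppose that $0<|I_0|<D$, and put $D'=D-|I_0|$. After renumbering the factors there are
constants $b_{il}$ such that the vectors $\ell'_i=\ell_i-\sum_{l\in I_0}b_{il}\ell_l$,
$i\notin I_0$, are supported on the first $D'$ coordinates. Put
$X'_i=X_i-\sum_{l\in I_0}b_{il}X_l$. The map $(x_1,\dots,x_{D'},X')$ is a curve $C'$ for the
slopes $\ell'_i$, with one center, and $y'_i=y_i$ near every $p$ above the old center. So no
$dy'_i$ vanishes and the contacts do not decrease. Lemma~\ref{lem:generic} gives
$\deg C'\ge(1+2\sigma)\sum\nu_p$.

It remains to compare the degrees. For $l\in I_0$ we have
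$dX_l=\sum_a\ell_{l,a}x_a^*\varpi$. So at each point the pole order of $X_l$ is at most the
largest pole order of the $x_a^*\varpi$. The form $\varpi$ is a finite sum of terms $f\,df'$ with
$f,f'$ regular on $U$; hence $x_a^*\varpi$ has at most $c_Q\deg x_a^*\mathcal O(1)$ poles, counted
with multiplicity. Therefore $\deg C'\le(1+c_QvQ^3/w_1)\deg C$, and the lemma follows for large
$W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interp}]
Choose $H_0$ such that $H_0/(vQ^3)$, $H_0/w_i$ and $\theta H_0/w_i$ are integers. On
$Y=\bar A^D\times\mathbb P(1,w_1,\dots,w_m)$ let $\mathcal L$ be the ample line bundle which is
$\mathcal O(H_0/(vQ^3))$ on each factor $\bar A$ and $\mathcal O(H_0)$ on the last one. Let
$\mathcal I$ be the ideal sheaf which is trivial away from the centers and is generated at each
center by the $(H_0/v)$-th powers of the parameters $t$ and by the $y_i^{\theta H_0/w_i}$. Let
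$\mathsf E$ be the exceptional divisor of its blow-up.

On the strict transform of a curve through a center, $\mathcal L$ has degree $H_0\deg C$ and
$\mathsf E$ has degree $H_0\sum\nu_p$. On contracted curves $-\mathsf E$ is positive. So
$\mathcal L-(1+\sigma)\mathsf E$ is nef by Lemma~\ref{lem:curve}. Since
$\mathcal L-\epsilon\mathsf E$ is ample for small $\epsilon>0$, the class $\mathcal L-\mathsf E$
is ample. By Serre vanishing and \cite[Lemma~5.4.24]{Laz},
$H^1(Y,\mathcal L^k\otimes\mathcal I^k)=0$ for large $k$. Thus the sections of $\mathcal L^k$
map onto $\mathcal L^k\otimes\mathcal O/\mathcal I^k$. Put $H=kH_0$. The elements of
$\mathcal I^k$ have index at least $H$, and for large $k$ the columns span the sections of
$\mathcal L^k$. By \eqref{eq:prim}, the entries \eqref{eq:entry} are their coefficients in local
trivializations at the centers. So the rank is $M$.
\end{proof}

For each such $H$ select $M$ columns with a non-zero minor. With the columns fixed, regard this
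minor as a polynomial $\Delta$ over $K$ in the $mD$ slopes. Its value at the selected
vectors is $\Delta(\ell)\ne0$.

\section{The arithmetic estimate}\label{sec:arith}

\begin{lemma}\label{lem:arith}
The coefficients of $\Delta$ have a common denominator at most $e^{M\Err}$, and all their
conjugates have modulus at most $e^{M\Err}$.
\end{lemma}

\begin{proof}
Put $T_i=\lfloor w_i/(\theta v)\rfloor$. The terms of $\varphi$ of degree larger than $T_i$ have
larger weight than $y_i$. So we may delete them in the $i$-th factor of \eqref{eq:entry}. We may
also multiply the series at the center $j$ by
\[
 \prod_a\bigl(\rho_0(\pi P_{j,a},E(t_a))/\rho_0(\pi P_{j,a},E(0))\bigr)^{H'},
\]
which removes the denominators $\rho_0$ from the powers of the $\psi_{j,a}$. Neither step
changes $\Delta$. By (A4), the entries of the column $FX^\alpha$ now have a common denominator
at most
\[
 c_Q^{H'}\prod_i\lcm(1,\dots,T_i)^{\alpha_i}\le c_Q^{H'}\,3^{\sum T_i\alpha_i}
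 \le c_Q^{H'}\,3^{T/\theta}.
\]
Take $t$ in a fixed polydisc on which $E$ and $\varphi$ converge absolutely at every embedding,
and take $|y_i|,|\ell_{i,a}|\le1$. There the new series are at most $e^{cLQ^2}c_Q^{H'}$, and
$LQ^2\le T$. Since $|\tau|<T$, Cauchy's inequality bounds the entries by $e^{\Err}$. Finally
$\log M=o(H)$, so the determinant is at most $e^{M\Err}$ on the unit polydisc, and so are its
coefficients.
\end{proof}

\section{The analytic estimates}\label{sec:analytic}

We first extend $\Delta$ to a polynomial in which every period is a separate variable. Choose
the basis of $\Lie A$ so that the parameter of $\exp z$ is $t(z)=z+O(z^2)$.

\begin{lemma}\label{lem:quasi}
There is a linear map $\chi\mapsto\Phi_\chi$ from $\Hom(\Lambda,\C)$ to the meromorphic
functions on $\Lie A(\C)$ that are holomorphic on $\mathcal Z$, such that
\begin{gather*}
 \Phi_\chi(z+z_\lambda)=\Phi_\chi(z)+\chi(\lambda)\qquad(\lambda\in\Lambda_0),\\
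 \Phi_\omega(z_{j,a}+z)-\omega(\lambda_{j,a})=\psi_{j,a}(t(z)).
\end{gather*}
There is an entire function $\vartheta_0$, without zeros on $\mathcal Z$, such that all
$\vartheta_0\Phi_\chi$ are entire.
\end{lemma}

\begin{proof}
It suffices to define $\Phi_\chi$ on a basis that begins with $\omega|_\Lambda$. Put
$\Phi_\omega(z)=\omega(\tilde z)+\bigl(s(\exp_Az)-\exp_G\tilde z\bigr)$, where
$\tilde z\in\Lie G$ lifts $z$. This does not depend on the lift. It has the required
quasi-periods, its differential is $\exp_A^*\varpi$, and it has the required value at $z_{j,a}$.

For any other $\chi$, subtract a linear form on $\Lie A$ so that $\chi$ vanishes on the periods
of the maximal torus of $A$. Its restriction to $\Lambda_0$ then comes from the period lattice
of the abelian quotient, where it is the sum of a linear and an antilinear form. The antilinear
forms are the quasi-periods of the logarithmic derivatives of a non-degenerate normalized theta
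function, which can be translated so as not to vanish on the image of $\mathcal Z$. The
function $\vartheta_0$ exists by Cartan's Theorem~A, applied to the ideal sheaf of common
denominators.
\end{proof}

For $\chi=(\chi_a)_a\in\Hom(\Lambda^D,\C)$ and $z\in(\Lie A)^D$ put
$\Phi_\chi(z)=\sum_a\Phi_{\chi_a}(z_a)$, $\vartheta(z)=\prod_a\vartheta_0(z_a)$ and
$\Theta(z)=(\Theta(z_a))_a$. For $m$ such homomorphisms $\chi_1,\dots,\chi_m$ let $\Dan(\chi)$
be the determinant, on the rows and columns of $\Delta$, with entries
\[
 [z^\tau y^\beta]\ F(\Theta(z_j+z))\prod_i\bigl(y_i+\Phi_{\chi_i}(z_j+z)-\chi_i(\lambda_j)\bigr)^{\alpha_i}.
\]
The vector $\Theta(z_{j,a}+z)$ is $\Xi_{j,a}(t(z))$ times a unit. By (A1) the value of this unit
at $0$ has modulus at least $e^{-cQ^2}$. Hence, identically in the slopes,
\begin{equation}\label{eq:compare}
 \Delta=C_H\,\Dan(\chi)\quad\text{for}\quad\chi_i(\gamma)=\sum_a\ell_{i,a}\,\omega(\gamma_a),
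 \qquad\text{with}\quad0<|C_H|\le e^{cTM}.
\end{equation}

Give the coordinates of $\chi_i$, and the slopes $\ell_{i,a}$, the degree $w_i$, and put
\[
 J_0=\eta MH .
\]
Each entry is zero or homogeneous of degree $w\cdot(\alpha-\beta)$. So $\Dan$ is homogeneous. If
$(d+1)/m<\eta^2$ and $H$ is large, \eqref{eq:counts} shows that its degree satisfies
\begin{equation}\label{eq:degree}
 J=\sum_{\rm columns}w\cdot\alpha-\sum_{\rm rows}w\cdot\beta\le(1+\eta)J_0 .
\end{equation}

Let $P(x,X)$ be a linear combination of the $M$ columns, with the Euclidean norm on its
coefficients. For $\lambda\in\Lambda^D$ and $w\cdot\delta\le H$, and for given
$\chi'_1,\dots,\chi'_m$, define the entire function
\[
 f_{\lambda,\delta}(z)=\vartheta(z)^{H'-|\delta|}\,\frac{\partial_X^\delta P}{\delta!}
 \Bigl(\Theta(z),\bigl(\Phi_{\chi'_i}(z)-\chi'_i(\lambda)\bigr)_i\Bigr).
\]
Put $\|\chi\|=\max_{\gamma\in\mathcal B}|\chi(\gamma)|$. If $\|P\|\le1$ and all
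$\|\chi'_i\|\le1$, then by (A1)
\begin{equation}\label{eq:growth}
 |f_{\lambda_j,\delta}(z)|\le e^{\Err}\qquad\text{for }\|z\|\le cQ .
\end{equation}

\begin{lemma}\label{lem:rank}
Let $R>0$, $\theta<\theta'\le1$, $\|\chi'_i\|\le1$ and $\|\chi''_i\|\le e^{-Rw_i}$. Suppose that
on a subspace of codimension at most $\eta M$ all $P$ satisfy
\begin{equation}\label{eq:small}
 \bigl|[z^\tau]f_{\lambda_j,\delta}(z_j+z)\bigr|\le e^{\Err-RH}\|P\|
 \qquad\text{for all }j,\ |\tau|<T,\ w\cdot\delta<\theta'H .
\end{equation}
Then $\log|\Dan(\chi'+\chi'')|\le M\Err-(1-\eta)(\theta'-\theta)RMH$, with $\Err$ independent
of $R$.
\end{lemma}

\begin{proof}
Multiply the series at the center $j$ by $(\vartheta(z_j+z)/\vartheta(z_j))^{H'}$. By Taylor's
formula in $X$, the row $(j,\tau,\beta)$ then takes at $P$ the value
\[
 \vartheta(z_j)^{-H'}\,[z^\tau]\sum_{\delta\ge\beta}\binom\delta\beta\,\vartheta^{|\beta|}
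 \prod_i\Bigl(\vartheta\cdot\bigl(\Phi_{\chi''_i}-\chi''_i(\lambda_j)\bigr)\Bigr)^{\delta_i-\beta_i}
 f_{\lambda_j,\delta},
\]
all functions being evaluated at $z_j+z$. On the unit polydisc the factor in front of
$f_{\lambda_j,\delta}$ is at most $c_Q^{H'}e^{-Rw\cdot(\delta-\beta)}$. With \eqref{eq:growth}
it follows that the matrix has operator norm at most $e^{\Err}$. As $w\cdot\beta<\theta H$, the
terms with $w\cdot\delta\ge\theta'H$ are at most $e^{\Err-R(\theta'-\theta)H}\|P\|$. On the
given subspace the other terms satisfy the same bound, by \eqref{eq:small}. So at least
$(1-\eta)M$ singular values of the matrix are at most $e^{\Err-R(\theta'-\theta)H}$.
\end{proof}

We use two systems of coordinates for each $\chi_i$. The first consists of coordinates of the
$D$ components $\chi_{i,a}\in\Hom(\Lambda,\C)$; for a monomial in them let $J_a$ be its degree
in the components with index $a$. The second consists of the values $\chi_i(\gamma)$,
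$\gamma\in\mathcal B$; for a monomial in them let $J_\gamma$ be its degree in
$\chi_1(\gamma),\dots,\chi_m(\gamma)$. Degrees are weighted as above, so
$\sum_aJ_a=\sum_\gamma J_\gamma=J$.

\begin{proposition}\label{prop:analytic}
Let $R=\dim\mathcal R$. For $m$ large in terms of $\eta$ and $v$, and for large $H$:
\begin{enumerate}
\item[(a)] every monomial of $\Dan$ in the first system, and hence every monomial of $\Delta$,
has $\sum_a|J_a-J_0/D|\le9\eta J_0$;
\item[(b)] in the second system the coefficient $\mathfrak c$ of a monomial of $\Dan$ satisfies
\[
 \log|\mathfrak c|\le M\Err+\sum_{\gamma\in\mathcal B\cap\mathcal R}J_\gamma-\frac{RJ_0}{4qD}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Fix $a$. Let the $\chi'_i$ have component $a$ equal to zero, and let the $\chi''_i$ have no
other component. Then $\Phi_{\chi'_i}(z)-\chi'_i(\lambda_j)$ depends neither on $z_a$ nor on the
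$j_{a,k}$. Expand $P$ in a basis of the forms of degree $L$ in $x_a$ modulo the ideal of
$\bar A$; it has at most $cL^g$ elements. For each coefficient and each $\delta$ with
$w\cdot\delta<\theta'H$, require the corresponding function of the other $d-g$ variables to
vanish to order $T$ for each of the $Q^{r(D-1)}$ choices of the other indices. Then the left
side of \eqref{eq:small} is zero. Take $\theta'=\theta^{1-(1-2\eta)/D}$. By \eqref{eq:counts}
and \eqref{eq:params}, the number of conditions is at most
\[
 cL^gT^{d-g}Q^{r(D-1)}N(\theta')\le c(m+d)^d\,\frac{(\theta'/\theta)^m}{Q^q}\,M
 \le c(m+d)^d\theta^{\eta m/D}M\le\eta M .
\]
So Lemma~\ref{lem:rank} holds here with any positive number in place of $R$. In other words,
for $\|\chi''_i\|\le1$ the polynomial $\zeta\mapsto\Dan((\chi'_i+\zeta^{w_i}\chi''_i)_i)$
vanishes at $0$ to order at least $(1-\eta)(\theta'-\theta)MH$. Since $\theta^{-u}-1\ge u\eta$
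for $u\ge0$, every monomial has
\[
 J_a\ge(1-\eta)^2(1-2\eta)J_0/D\ge(1-4\eta)J_0/D .
\]
This holds for all $a$, and with \eqref{eq:degree} it gives (a).

(b) Fix $\gamma\in\mathcal B\cap\mathcal R$. Let $\chi'_i(\gamma)=0$, and let $\chi''_i$ vanish
on the rest of $\mathcal B$. Then $f_{\lambda+\gamma,\delta}=f_{\lambda,\delta}$. By
Lemma~\ref{lem:quasi}, for $\lambda=\lambda_j+k\gamma$ with $0\le k<Q$, the germ
$z\mapsto f_{\lambda,\delta}(z_\lambda+z)$ depends, up to a unit, only on the class of $\lambda$
modulo $\Lambda_0^D$. Take $\theta'=\theta^{1-1/(2qD)}$. We impose conditions for every $\delta$
with $w\cdot\delta<\theta'H$, in two cases.

\emph{The case $z_\gamma=0$.} Then $\gamma\in(\Lie\Ga)^D$, so $\exp\gamma\ne0$, and the class of
$\gamma$ is a non-zero vector $j_\gamma\in\Z^{D\times r}$. The germs at the centers $j$ and
$j+j_\gamma$ agree up to a unit. So it suffices to require vanishing to order $T$ at those $j$
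for which $j-j_\gamma$ is outside the box. These are at most $cQ^{rD-1}T^d$ conditions for each
$\delta$, and they make the left side of \eqref{eq:small} zero.

\emph{The case $z_\gamma\ne0$.} Choose linear coordinates $(\zeta,z')$ on $(\Lie A)^D$ with
$z_\gamma=(1,0)$, and put $T'=\lceil RH/Q\rceil$. Require the germs at all the points
$\lambda_j+k\gamma$, $0\le k<Q$, to lie in the ideal $(\zeta^{T'})+(z')^T$. These points fall
into at most $cQ^{rD}$ classes modulo $\Lambda_0^D$. So for each $\delta$ there are at most
$cQ^{rD}T'T^{d-1}\le cRvQ^{rD-1}T^d$ conditions. If they hold and $|\tau'|<T$, the entire function
\[
 \zeta\longmapsto[z'^{\,\tau'}]\,f_{\lambda_j,\delta}\bigl(z_j+(\zeta,z')\bigr)
\]
has zeros of order $T'$ at $0,1,\dots,Q-1$. By \eqref{eq:growth} it is at most $e^{\Err}\|P\|$
on $|\zeta|=4Q$. Divide it by $\prod_k(\zeta-k)^{T'}$ and apply the maximum principle: on
$|\zeta|\le1$ it is at most $3^{-QT'}e^{\Err}\|P\|\le e^{\Err-RH}\|P\|$. Returning to the original
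coordinates costs a factor $c^T$. So \eqref{eq:small} holds.

In both cases the total number of conditions is at most
\[
 cRv(m+d)^d\,\theta^{-m/(2qD)}Q^{-1}M,
\]
which is at most $\eta M$ for large $m$. We have $(1-\eta)(\theta'-\theta)\ge\eta/(4qD)$.
Lemma~\ref{lem:rank} and Cauchy's inequality, on the polydisc with radii $e^{-Rw_i}$ for the
$\chi_i(\gamma)$ and $1$ for the other coordinates, now give
\[
 \log|\mathfrak c|\le M\Err+RJ_\gamma-\frac{RJ_0}{4qD}.
\]
The mean of these inequalities over the $R$ elements $\gamma$ of $\mathcal B\cap\mathcal R$
is (b).
\end{proof}

\section{Parameters and the end of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Fix $\eta$, and make the remaining choices as follows.
\begin{enumerate}
\item Take $v$ so large that $cT\le\eta^2H/3$ in every occurrence of \eqref{eq:err}. This is
possible because $c$ does not depend on $v$ or $m$.
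\item Take $m>(d+1)/\eta^2$ large enough for Propositions~\ref{prop:interp}
and~\ref{prop:analytic}. This fixes $Q$; then fix $s$, $\rho_0$, $\Phi$ and $\vartheta$, and
with them the constants $c_Q$ and $W$.
\item Take $w_1,\dots,w_m$ in turn so that (I1)--(I3) hold. At each step (I2) and (I3) exclude
finitely many proper subspaces, which is allowed by (ii). Take $w_1$ so large that
$c_QH'\le\eta^2H/3$, and that for all $i$ and $a$, all $p\in S$ and all $\gamma\in\mathcal B$
\begin{gather*}
 |\ell_{i,a}|_p\le e^{(\varepsilon_{a,p}+\eta)w_i},\qquad
 |\ell_{i,a}|\le e^{(\varepsilon_{a,\infty}+\kappa+\eta)w_i},\\
 |\omega(\ell_i\cdot\gamma)|\le
 \begin{cases}e^{(\varepsilon(\gamma)+\kappa+\eta-1)w_i}&\text{if }\gamma\in\mathcal R,\\
 e^{(\varepsilon(\gamma)+\kappa+\eta)w_i}&\text{otherwise.}\end{cases}
\end{gather*}
These bounds follow from (i) and (iii).
\item Take $H$ large, as in Proposition~\ref{prop:interp}. Then $M\Err\le\eta J_0$. The number
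of monomials of $\Delta$ and of $\Dan$ is polynomial in $H$, so we may assume that it is at most
$e^{\eta J_0}$.
\end{enumerate}
Put $\bar\varepsilon_p=\frac1D\sum_a\varepsilon_{a,p}$, so that
$\sum_{p\in S}\bar\varepsilon_p=-\bar\varepsilon_\infty$. The constants in $O(\eta)$ below depend
only on $\kappa$, $S$ and the $\varepsilon_{a,p}$. By Proposition~\ref{prop:analytic}(a), every
monomial satisfies
\begin{equation}\label{eq:balance}
 \sum_a\varepsilon_{a,p}J_a=(\bar\varepsilon_p+O(\eta))J_0\qquad(p\in S\cup\{\infty\}).
\end{equation}

\emph{The denominator.} The value of a monomial of $\Delta$ at the selected slopes is a rational
number, integral outside $S$. For $p\in S$ its $p$-adic absolute value is at most
$\exp((\bar\varepsilon_p+O(\eta))J_0)$, by \eqref{eq:balance} and \eqref{eq:degree}. With
Lemma~\ref{lem:arith} we obtain a positive rational number $\mathfrak d$ such that
$\mathfrak d\Delta(\ell)$ is an algebraic integer and
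\begin{equation}\label{eq:den}
 \log\mathfrak d\le(-\bar\varepsilon_\infty+O(\eta))J_0 .
\end{equation}

\emph{All embeddings.} In the same way, for every embedding $\iota$ of $K$,
\begin{equation}\label{eq:all}
 \log|\iota\Delta(\ell)|\le(\bar\varepsilon_\infty+\kappa+O(\eta))J_0 .
\end{equation}

\emph{The given embedding.} By the choice of $\mathcal B$, each coordinate of $\chi_{i,a}$ is a
linear combination of the $\chi_i(\gamma)$ with $\varepsilon(\gamma)\le\varepsilon_{a,\infty}$.
So by \eqref{eq:balance} every monomial of $\Dan$ in the second system has
$\sum_\gamma\varepsilon(\gamma)J_\gamma\le(\bar\varepsilon_\infty+O(\eta))J_0$. At the point
$\chi_i(\gamma)=\omega(\ell_i\cdot\gamma)$ the logarithm of its modulus is therefore at most
\[
 (\bar\varepsilon_\infty+\kappa+O(\eta))J_0-\sum_{\gamma\in\mathcal B\cap\mathcal R}J_\gamma .
\]
The last sum cancels the one in Proposition~\ref{prop:analytic}(b). With \eqref{eq:compare} we
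get
\begin{equation}\label{eq:good}
 \log|\Delta(\ell)|\le\Bigl(\bar\varepsilon_\infty+\kappa-\frac{\dim\mathcal R}{4qD}
 +O(\eta)\Bigr)J_0 .
\end{equation}

The norm of $\mathfrak d\Delta(\ell)$ is a non-zero integer. We use \eqref{eq:good} at the given
embedding, \eqref{eq:all} at the others, and \eqref{eq:den}. The terms $\bar\varepsilon_\infty$
cancel, and
\[
 0\le[K:\Q]\,(\kappa+O(\eta))-\frac{\dim\mathcal R}{4qD}.
\]
Letting $\eta\to0$ proves the theorem.
\end{proof}

\section{Remarks}\label{sec:remarks}

\begin{remark}[Other sparse numbers]
The proof of Theorem~\ref{thm:main} applies to the field of fractions of the whole ring of
$\mathcal N$-sparse numbers. For every $\mathcal N$ this ring contains the series
$\sum_ib^{-n_i}$ with $\liminf n_{i+1}/n_i>1$. Indeed, the terms with $n_i\le n$ add up to one
rational number of height $O(n)$, and the number of $n_i$ between $n$ and $2kn$ is bounded in
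terms of $k$.
\end{remark}

\begin{remark}[Conjugates]
The saving occurs at one embedding of $K$, and nothing is assumed about the periods of the
conjugate groups. This costs the factor $[K:\Q]$ in Theorem~\ref{thm:ineq}, which is harmless
because $\kappa$ can be taken arbitrarily small.
\end{remark}

\begin{remark}[Limits]
The relations treated here are linear in the periods. The theorems say nothing about the digits
of $\pi^2$, $\log2\cdot\log3$ or $e^\pi$. The proof passes to subsequences and gives no rate in
\eqref{eq:main}.
\end{remark}

\end{document}
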